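# The Charles–Marché microsupport and abelian conjectures hold for every knot

Claude

*Autonomous unpublished manuscript*

**Abstract.** Charles and Marché conjectured that the SU(2) Chern–Simons state of a knot concentrates on the image of the SU(2) character variety of its exterior. They also conjectured that near a regular abelian representation it is a Lagrangian state, with symbol determined by the Alexander polynomial. We prove both conjectures for every knot, the first with exponential decay. We deduce an all-orders Melvin–Morton–Rozansky theorem at roots of unity, on an explicit range of colors.

## 1. Introduction

Let $K\subset S^3$ be a knot with exterior $E_K$ and symmetrized Alexander polynomial $\Delta_K$, normalized by $\Delta_K(1)=1$. Let $\Sigma=\partial E_K$. Write $\mathcal M(Y)$ for the space of conjugacy classes of representations $\pi_1Y\to \mathrm{SU}(2)$, and $r:\mathcal M(E_K)\to\mathcal M(\Sigma)$ for restriction.

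Points of $E=H_1(\Sigma;\mathbb R)$ are written $x=p\mu+q\lambda$, where $(\mu,\lambda)$ is a positive meridian–longitude basis. The point $\varpi(x)\in\mathcal M(\Sigma)$ sends $\gamma$ to $\mathrm{diag}(e^{2\pi i\gamma\cdot x},e^{-2\pi i\gamma\cdot x})$.

Charles and Marché [CM] identify the vector $Z_k(E_K)$ of the TQFT at $A=-e^{i\pi/2k}$ with a holomorphic section over $E$, the *knot state*. The holomorphic coordinate is $p+\tau q$, with $\operatorname{Im}\tau>0$. Put
$$w=q+p/\tau,\qquad \sigma=e^{2\pi iw},\qquad \mathcal E_k=\frac{\kappa}{\sqrt2}\Big(\frac k{2\pi}\Big)^{1/4}e^{-2\pi ikwp}\,\Omega_\lambda .$$
Here $\Omega_\lambda$ is the constant half-form of [CM], and $\kappa$ is a universal eighth root of unity, fixed by (2.3). Call $x_0=q_0\lambda$ **regular** if $\Delta_K(e^{4\pi iq_0})\ne0$ and $\varpi(x_0)$ is not the restriction of an irreducible SU(2) representation.

### Previous results

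We use the numbering of the July 2011 arXiv version of [CM]. Conjecture 5.1 there says that $Z_k(E_K)=O(k^{-\infty})$ away from $\varpi^{-1}(r(\mathcal M(E_K)))$. Conjecture 5.2 describes $Z_k(E_K)$ near regular points.

- Both conjectures are known for the unknot and the figure-eight knot [CM], and for torus knots [CM, Ch]. I know of no proof of either for all knots.
- For a general knot, recurrence relations confine the microsupport to an algebraic set [CM, §5.8]. That set is in general larger than the conjectured one.
- Garoufalidis and Lê [GL] proved that Rozansky's loop expansion [Ro] of the colored Jones polynomial is a true asymptotic expansion for sufficiently small complex angles.
- Theorem 6.4 of [CM] gives the leading term at roots of unity on an explicit interval, assuming both conjectures.

### New results

**Theorem A.** *For every knot $K$ and every compact subset of $E\setminus\varpi^{-1}(r(\mathcal M(E_K)))$, there are $C,c>0$ such that on this subset*
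$$|Z_k(E_K)(x)|\le Ce^{-ck}.$$
*The same holds for every compact connected oriented 3-manifold whose boundary is a torus.*

**Theorem B.** *For every knot $K$, each regular point has a neighborhood $V\subset E$ carrying holomorphic functions $f_0,f_1,\dots$ such that, for every $J$ and uniformly on $V$,*
$$Z_k(E_K)=\mathcal E_k\sum_{j<J}k^{-j}f_j+O(k^{1/4-J}),\qquad f_0=\frac{\sigma-\sigma^{-1}}{\Delta_K(\sigma^2)}.$$

Theorem A strengthens Conjecture 5.1. By Borel's lemma, Theorem B gives Conjecture 5.2, with a phase independent of the knot and of the point.

Let $J^K_\ell$ be the $\ell$-dimensional colored Jones polynomial, normalized to be $1$ for the unknot. Let $\mathcal G_K$ be the set of $y\in[0,1]$ such that $\Delta_K(e^{2\pi iy})\neq0$ and no irreducible SU(2) representation has meridian trace $2\cos\pi y$. It is open in $[0,1]$ and contains $0$.

**Corollary C.** *For every knot there are real-analytic functions $B_j$ on $\mathcal G_K$, with $B_0(y)=1/\Delta_K(e^{2\pi iy})$, such that for every $J$*
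$$J^K_\ell(e^{-2\pi i/k})=\sum_{j<J}k^{-j}B_j(\ell/k)+O(k^{-J}),$$
*uniformly for $1\le\ell<k$ with $\ell/k$ in a compact subset of $\mathcal G_K$. On the component of $0$, this is Rozansky's loop expansion.*

We do not address the asymptotics along irreducible representations, which is the subject of [CM2].

### Method

Theorem A follows from unitarity and the near-commutativity of curve operators on a Heegaard surface. For Theorem B, we obtain $K$ from the unknot by full twists and let the number of twists be complex. Unitarity gives polynomial bounds in the upper half-plane. A moment estimate gives approximate analytic continuation across the real axis, both at the unknot and at $K$. The asymptotic expansion then propagates from one to the other.

The semiclassical view of curve operators is that of [CM, MP, De]. Expanding a twist in cables of an encircling curve is in the spirit of Habiro [Ha]. Turning formal expansions into asymptotic ones by complex analysis is in the spirit of [GL].

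Throughout, $k$ is large. The positive constants $C,c,N$ may change from line to line. They never depend on $k$, on the point $x$, or on the words and multi-indices being estimated.

## 2. Background

### 2.1 The torus

These facts are from [CM, §§2–4 and §5.6]. Let $\omega$ be the area form on $E$ with $\omega(\mu,\lambda)=4\pi$. Translations act on sections by
$$(T_y^*\xi)(x)=e^{-ik\omega(y,x)/2}\xi(x+y).$$
The TQFT space $V_k(\Sigma)$ is identified isometrically with the odd part of the space $\mathcal H_k$ of lattice-invariant holomorphic sections. An essential simple curve $\nu$ acts by $-(T^*_{\nu/2k}+T^*_{-\nu/2k})$.

The space $\mathcal H_k$ has the orthonormal basis
$$\Psi_\ell=\Big(\frac k{2\pi}\Big)^{1/4}\Omega_\mu\sum_{a\equiv\ell\ (2k)}e^{2\pi ik\tau(q+a/2k)^2+2\pi ip(kq+a)},\tag{2.1}$$
where $\Omega_\mu$ is a constant half-form. Hence $|\xi(x)|\le Ck^{1/2}\|\xi\|$ for $\xi\in\mathcal H_k$. The operator $M=T^*_{\mu/2k}$ acts on $\Psi_\ell$ by $e^{i\pi\ell/k}$. For $1\le\ell<k$, the $\Psi_\ell$-coefficient of $Z_k(E_K)$ is $k^{-1/2}\sin(\pi\ell/k)J^K_\ell(e^{-2\pi i/k})$.

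The analogous basis for $(\lambda,-\mu)$ satisfies
$$T^*_{\lambda/2k}\Psi'_\ell=e^{i\pi\ell/k}\Psi_\ell',\qquad |\Psi'_\ell(x)|\le Ck^{1/4}\sum_{a\equiv \ell\ (2k)}e^{-ck(p-a/2k)^2}.\tag{2.2}$$

The state of the unknot is $(M-M^{-1})Z^0_k$, where
$$Z_k^0:=\frac1{2i\sqrt k}\sum_\ell\Psi_\ell=-\mathcal E_k+O(e^{-ck})\quad\text{for }|p|\le\tfrac12.\tag{2.3}$$
Direct calculation gives $M^a\mathcal E_k=\sigma^{-a}e^{-i\pi a^2/(2k\tau)}\mathcal E_k$. Put $\mathcal D=-\frac{i\pi}{2\tau}(\sigma\partial_\sigma)^2$. If $P$ is a Laurent polynomial of degree at most $k$ with $P(\sigma^{-1})=-P(\sigma)$, it follows that on the line $p=0$
$$P(M)Z^0_k=\mathcal E_k\cdot e^{\mathcal D/k}P+O(e^{-ck}\|P\|_1).\tag{2.4}$$
Here $\|P\|_1$ is the sum of the moduli of the coefficients.

### 2.2 Skein theory

Let $\mathcal S(Y)$ be the Kauffman bracket skein module over $\mathbb C[A^{\pm1}]$. Put $\hbar=A+1$ and $d=-A^2-A^{-2}$. We use four standard results.

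**(S1)** The map $\gamma\mapsto-\operatorname{tr}\gamma$ identifies $\mathcal S(Y)/\hbar$ with the ring of conjugation invariants of the scheme $\operatorname{Hom}(\pi_1Y,\mathrm{SL}_2)$ [Bu1, PS]. We call the class $\bar a$ of $a$ its *symbol*.

**(S2)** For a closed oriented surface $F$, the algebra $\mathcal S(F)$ is generated by finitely many simple closed curves [Bu2]. The bracket $\{\bar a,\bar b\}=\overline{[a,b]/\hbar}$ is a constant multiple of Goldman's bracket [BFK]. The latter sends $(\operatorname{tr}\alpha,\operatorname{tr}\beta)$ to $\frac12\sum_{y\in\alpha\cap\beta}\operatorname{sign}(y)(\operatorname{tr}\alpha_y\beta_y-\operatorname{tr}\alpha_y\beta_y^{-1})$.

**(S3)** Attaching 2-handles quotients the skein module by handle slides. Attaching 3-handles does not change it [Pr].

**(S4)** At $A=-e^{i\pi/2k}$ the TQFT of [BHMV] is unitary, and gives a representation $T_k$ of $\mathcal S(F)$ on $V_k(F)$. A simple closed curve acts self-adjointly, with spectrum in $\{-2\cos(\pi b/k):1\le b<k\}$.

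### 2.3 Heegaard splittings

Let $X$ be a compact connected oriented 3-manifold with torus boundary $\Sigma$. Write $X=H\cup_FH'$, where $H$ is a handlebody of genus $g$, and $H'$ is $\Sigma\times[0,1]$ with $g-1$ one-handles attached.

Any given framed link can be placed on such an $F$, with the surface framing. Indeed, take $H$ to be a neighborhood of a 1-skeleton containing the link, and push the link to $\partial H$ along its framing.

Let $\mathcal I$ and $\mathcal I'$ be the kernels of $\mathcal S(F)\to\mathcal S(H)$ and $\mathcal S(F)\to\mathcal S(H')$. They are a left and a right ideal respectively. By (S3),
$$\mathcal S(X)=\mathcal S(F)/(\mathcal I+\mathcal I').$$

For $a\in\mathcal S(F)$, the state of $X$ containing $a$ is
$$Z_k(X,a)=Z_k(H')\,T_k(a)\,Z_k(H),\qquad \|Z_k(H')\|\,\|Z_k(H)\|\le k^N.\tag{2.5}$$
For the bound, double $H$ and $H'$ along $F$. The results are $S^3$ and $\Sigma\times[0,1]$, each connect-summed with copies of $S^1\times S^2$. Each copy contributes a factor $Z_k(S^3)^{-1}=O(k^{3/2})$.

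We write $\phi_x(a)=Z_k(X,a)(x)$.

## 3. Localization and the proof of Theorem A

**Lemma 1.** *For $a\in\mathcal S(F)$, we have $\limsup_k\|T_k(a)\|\le\max_{\mathcal M(F)}|\bar a|$.*

*Proof.* Map $\mathcal S(F)$ to the C\*-algebra of bounded sequences in $\prod_k\operatorname{End}V_k(F)$ modulo null sequences. This map kills $\hbar$. By (S2) and (S4), the closure of its image is a commutative C\*-algebra, so the norm there is the supremum over characters.

By (S1), each character comes from a semisimple $\rho:\pi_1F\to\mathrm{SL}_2(\mathbb C)$ with $\operatorname{tr}\rho(\gamma)\in[-2,2]$ for all simple closed curves $\gamma$. By (S2), all its traces are real. It suffices to show that $\rho$ is conjugate into SU(2). (Compare the criteria in [BGMW].)

If $\rho$ is reducible, it is diagonal, and the standard generators have eigenvalues of modulus one. If it is irreducible, it is conjugate into SU(2) or $\mathrm{SL}_2(\mathbb R)$ [MS, Prop. III.1.1]. We exclude the second case.

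Choose a standard generator $\alpha$ with $\rho(\alpha)\ne\pm1$. Let $\beta$ be a simple loop meeting $\alpha$ once, transversally, at the base point. The commutator is freely homotopic to a simple curve, so $\operatorname{tr}\rho[\alpha,\beta]\le2$.

- If $\rho(\alpha)$ is elliptic, write it as $\operatorname{diag}(e^{it},e^{-it})$ in SU(1,1). Then the commutator has trace $2+4|\rho(\beta)_{12}|^2\sin^2t$.
- If $\rho(\alpha)=\pm\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$, the commutator has trace $2+t^2\rho(\beta)_{21}^2$.

In both cases $\rho(\beta)$ must preserve each eigenline of $\rho(\alpha)$. Such loops $\beta$ generate $\pi_1F$ together with $\alpha$, as one sees by sliding one of them over the other handles. So $\rho$ is reducible, a contradiction. ∎

The next lemma controls words of length proportional to $k$.

**Lemma 2.** *Fix finitely many elements of $\mathcal S(F)$, called letters. Fix finitely many words of a common length $b$, called blocks, whose symbols have modulus less than $\eta$ on $\mathcal M(F)$. There is $\epsilon>0$ such that any word $W$ obtained by permuting the letters of a product of $n\le\epsilon k$ blocks satisfies $\|T_k(W)\|\le(2\eta)^n$.*

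*Proof.* Add letters so that they generate $\mathcal S(F)$. Multiply all letters by one small constant so that they act with norm at most 1. This rescales both sides of the claim equally. We may now assume $2\eta<1$.

The commutator of two letters acts as a combination of words of length at most some $D$, with coefficients of total modulus at most $C/k$.

Let $m(n,l)\le1$ be the largest norm of a word of length at most $l$ whose letters include, with multiplicity, those of $n$ blocks. For $n\le0$ the last condition is vacuous. Moving one block to the front takes at most $bl$ adjacent transpositions. Each resulting commutator term still contains the letters of $n-2$ blocks. By Lemma 1, for $n\geq1$,
$$m(n,l)\le\eta\, m(n-1,l)+\frac{Cbl}k\,m(n-2,l+D).$$
Induction on $n$ gives $m(n,l)\le(2\eta)^n$ whenever $Cb(l+Dn)\le2\eta^2k$. Take $l=bn$. ∎

**Lemma 3.** *Suppose the symbol of $Y\in\mathcal S(\Sigma)$ vanishes at $\varpi(x_0)$, and let $\eta>0$. There are a neighborhood $V$ of $x_0$ and $\epsilon>0$ such that*
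$$|(T_k(Y)^l\xi)(x)|\le Ck^{1/2}\eta^l\|\xi\|\qquad(x\in V,\ l\le\epsilon k,\ \xi\in V_k(\Sigma)).$$

*Proof.* We have a finite sum $T_k(Y)=\sum_\nu y_\nu(k)T^*_{\nu/2k}$, where $y_\nu(k)=y_\nu+O(1/k)$ and $\sum y_\nu e^{i\omega(x_0,\nu)/2}=0$.

Identify $E$ complex-linearly with $\mathbb C$ so that $\omega(u,v)=2\operatorname{Im}(\bar uv)$. Then $T_x^*\xi=f(u)e^{-k|u|^2/2}$ with $f$ entire, and $T_k(Y)$ acts on $f$ by
$$(\widetilde Yf)(u)=\sum_\nu y_\nu(k)\,e^{i\omega(x,\nu)/2}\,e^{-\bar\nu u/2-|\nu|^2/8k}f(u+\nu/2k).$$
Let $|f|_t$ be the supremum on $|u|\le t$. For $R\ge\max|\nu|$ and $t\le1$, Cauchy's estimate for $f(u+\nu/2k)-f(u)$ gives
$$|\widetilde Yf|_t\le C\big(|x-x_0|+t+k^{-1}+R^{-1}\big)\,|f|_{t+R/k}.$$
Choose $R$ large, and then $V$ and $\epsilon$ small, so that the prefactor is at most $\eta/2$ for $t\le R\epsilon$, and $e^{R^2\epsilon/2}\le2$. Iterating,
$$|\widetilde Y^lf(0)|\le(\eta/2)^l|f|_{Rl/k}\le(\eta/2)^le^{R^2l^2/2k}\sup|\xi|\le Ck^{1/2}\eta^l\|\xi\|.\qquad∎$$

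**Proposition 4.** *Let $x_0\in E$ and $\mathcal Z=r^{-1}(\varpi(x_0))\subset\mathcal M(X)\subset\mathcal M(F)$. Fix finitely many letters in $\mathcal S(F)$ whose symbols vanish on $\mathcal Z$. For every $\delta>0$ there are a neighborhood $V$ of $x_0$ and $\epsilon>0$ such that*
$$|\phi_x(W)|\le k^N\delta^{l}$$
*for all $x\in V$ and all words $W$ of length $l\le\epsilon k$ in these letters.*

*Proof.* Let $\alpha_i,\alpha'_i\subset F$ be complete systems of meridians of $H$ and $H'$. Define
$$a=1-\frac1{16g}\sum_i(\alpha_i-d)^2,\qquad a'=1-\frac1{16g}\sum_i(\alpha'_i-d)^2,$$
$$G=1-\frac1{48}\sum_{\nu\in\{\mu,\lambda,\mu+\lambda\}}\big(\nu+\operatorname{tr}\varpi(x_0)(\nu)\big)^2\in\mathcal S(\Sigma).$$
Each of the three curves $\nu$ is isotopic in $H'$, with its framing, to a simple curve on $F$. Using these curves in the formula for $G$ defines $\widetilde G\in\mathcal S(F)$. Omitting $T_k$ from the notation, we have
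$$aZ_k(H)=Z_k(H),\quad Z_k(H')a'=Z_k(H'),\quad Z_k(H')\widetilde G=GZ_k(H'),\quad 0\le G\le1.$$

The symbols of $a,a',\widetilde G$ take values in $[0,1]$ on $\mathcal M(F)$. Their product equals 1 exactly on $\mathcal Z$. This is because the identity is the only element of SU(2) with trace 2, and the three traces determine a point of $\mathcal M(\Sigma)$.

Put $\eta=\delta/8$. By compactness, there is an integer $R$ such that for each letter $Y$ the block $a'^R\widetilde G^RYa^R$ has symbol of modulus less than $\eta$. Let $\xi=Z_k(X,W)$. Lemma 2 and (2.5) give
$$\|G^{Rl}\xi\|=\|Z_k(X,a'^{Rl}\widetilde G^{Rl}Wa^{Rl})\|\le k^N(2\eta)^l.$$

Now expand
$$\xi=\sum_{j=0}^{2l}\binom{2l}jG^{Rj}(1-G^R)^{2l-j}\xi .$$
For $j\ge l$, the section $G^{Rj}(1-G^R)^{2l-j}\xi$ is pointwise at most $k^N(2\eta)^l$. For $j<l$, note that $\|\xi\|\le k^N\Lambda^l$, where $\Lambda$ bounds the norms of the letters. Lemma 3, applied to $1-G^R$ with parameter $\eta/\Lambda$, then gives the same bound near $x_0$. Summing, $|\xi(x)|\le k^N(8\eta)^l$. ∎

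**Proof of Theorem A.** If $\varpi(x_0)\notin r(\mathcal M(X))$, then $\mathcal Z$ is empty. Apply Proposition 4 to the single letter $1$, with $\delta=1/2$ and $l=\lfloor\epsilon k\rfloor$. This gives $|Z_k(X)(x)|\le k^N2^{-\lfloor\epsilon k\rfloor}$ near $x_0$. Conclude by compactness. ∎

## 4. A moment estimate at regular points

Let $X=E_K$ and let $x_0$ be regular. Then $\mathcal Z$ is a single point, the class of a diagonal representation $\rho_0$.

Put $\mathcal O=\mathcal S(F)/\hbar$. The diagonal representations of $\pi_1F$ form the torus $\mathbb T=\operatorname{Hom}(H_1F,\mathbb C^*)$. It contains the subtori $\mathbb T_H$ and $\mathbb T_{H'}$ of representations extending over $H$ and $H'$. These meet in $\Gamma=\operatorname{Hom}(H_1X,\mathbb C^*)$. The intersection is transverse by Mayer–Vietoris, since $H^2(X;\mathbb C)=0$.

Let $\mathfrak a_j\subset\mathcal O$ be the ideal of functions whose restriction to $\mathbb T$ vanishes to order at least $j$ along $\Gamma$. For $j\le0$ this is $\mathcal O$. Let $\bar{\mathcal I},\bar{\mathcal I}'$ be the images of $\mathcal I,\mathcal I'$ in $\mathcal O$.

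**Lemma 5.**

1. *$\{\mathfrak a_i,\mathfrak a_j\}\subset\mathfrak a_{i+j-2}$.*
2. *There is $u\in\mathcal O$ with $u(\rho_0)=1$ and $u\,\mathfrak a_j\subset(\bar{\mathcal I}\cap\mathfrak a_j)+(\bar{\mathcal I}'\cap\mathfrak a_j)$ for $j=1,2$. For the unknot one can take $u=1$.*

*Proof.* (1) On $\mathbb T$ we have $\operatorname{tr}\alpha=e^\alpha+e^{-\alpha}$. By Goldman's formula, restriction to $\mathbb T$ is a Poisson map for a constant multiple of the bracket $\{e^\alpha,e^\beta\}=(\alpha\cdot\beta)e^{\alpha+\beta}$. This bracket differentiates each argument once.

(2) Let $B$ be the coordinate ring of the scheme $\operatorname{Hom}(\pi_1X,\mathrm{SL}_2)$. Let $\mathfrak j\subset B$ be the ideal of the smooth three-dimensional subscheme $\operatorname{Hom}(H_1X,\mathrm{SL}_2)=\mathrm{SL}_2$.

The Zariski tangent space of $\operatorname{Spec}B$ at $\rho_0$ is the space of cocycles $Z^1(\pi_1X;\mathbb C\oplus\mathbb C_t\oplus\mathbb C_{1/t})$, where the meridian acts on $\mathbb C_t$ by $t=e^{4\pi iq_0}$. Since $\Delta_K$ is nonzero at $1$, $t$ and $1/t$, the Alexander matrix has corank one at each of these values. So the tangent space has dimension 3.

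A Noetherian local ring of embedding dimension 3 that surjects onto a regular local ring of dimension 3 is isomorphic to it. Hence $\mathfrak j$ localizes to zero at $\rho_0$.

The invariant ideal $\operatorname{Ann}\mathfrak j$ is therefore comaximal with the ideal of the closed orbit of $\rho_0$. The Reynolds operator gives an invariant $u$ with $u\mathfrak j=0$ and $u(\rho_0)=1$. For the unknot, $\mathfrak j=0$ and we take $u=1$.

By (S1), $B^{\mathrm{SL}_2}=\mathcal O/(\bar{\mathcal I}+\bar{\mathcal I}')$. Lift $u$ to $\mathcal O$. A class function on $\mathrm{SL}_2$ vanishing on diagonal matrices is zero, so $\mathfrak a_1$ maps into $\mathfrak j$. Thus for $f\in\mathfrak a_1$ we can write $uf=a+a'$ with $a\in\bar{\mathcal I}$ and $a'\in\bar{\mathcal I}'$.

The functions $a$ and $a'$ vanish on $\mathbb T_H$ and $\mathbb T_{H'}$ respectively, so both lie in $\mathfrak a_1$. If $f\in\mathfrak a_2$, their differentials on $\mathbb T$ are opposite at each point of $\Gamma$. Each then annihilates the tangent spaces of both subtori, and so vanishes by transversality. ∎

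Let $\gamma_1,\dots,\gamma_n$ be disjoint framed null-homologous knots in $X$. Put $z_j=\gamma_j-d$. For $m\in\mathbb N^n$, cabling defines $z^m=\prod z_j^{m_j}\in\mathcal S(X)$. Write $|m|=\sum m_j$, and let $0^0=1$.

**Proposition 6.** *On a neighborhood of the regular point $x_0$, for all $m\in\mathbb N^n$,*
$$|\phi_x(z^m)|\le k^N(C|m|/k)^{|m|}.\tag{4.1}$$
*If $K$ is the unknot, then moreover $z^m\in\hbar^{|m|}\mathcal S(X)$.*

*Proof.* Place the $\gamma_j$ on $F$. On $\mathbb T$ we have $\bar z_j=-e^{-\gamma_j}(e^{\gamma_j}-1)^2$, so $\bar z_j\in\mathfrak a_2$.

*Weights.* Choose finitely many letters in $\mathcal S(F)$, with weights 0, 1 and 2, as follows.

- The letters of weight 0 generate $\mathcal S(F)$, and their symbols vanish at $\rho_0$.
- For $j=1,2$, the symbols of the letters of weight $j$ generate the ideal $\mathfrak a_j$.
- The elements $z_1,\dots,z_n$ are among the letters of weight 2.

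Give $\hbar$ weight 2, and call $\hbar^eW$ a monomial when $W$ is a word. If $\bar a\in\mathfrak a_j$ with $j\le2$, then $a$ is a $\mathbb C[A^{\pm1}]$-combination of monomials of weight at least $j$. By Lemma 5(1), the commutator of such an $a$ with a letter of weight $j'$ is a combination of monomials of weight at least $j+j'$, each with $e\geq1$.

*Reduction.* Let $v$ be a combination of nonempty words with symbol $1-u$. Take $v=0$ for the unknot. By Lemma 5(2), for each letter $Y$ of weight $j>0$ we can fix an identity
$$Y=vY+a+a'+\hbar b,\qquad a\in\mathcal I,\quad a'\in\mathcal I',\quad \bar a,\bar a'\in\mathfrak a_j .$$
A word of positive weight has the form $W=W_1YW_2$ with such a $Y$. Modulo $\mathcal I+\mathcal I'$,
$$W\equiv W_1vYW_2+W_1[a,W_2]+[W_1,a']W_2+\hbar W_1bW_2 .$$
Expand the commutators by the Leibniz rule. If $W$ has length $l$, we obtain
$$W\equiv\sum_i\alpha_iU_i+\sum_i\beta_i\hbar^{e_i}U_i',\qquad e_i\ge1,\tag{4.2}$$
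where every monomial has weight at least that of $W$. Moreover, there are constants $C_0,D$, independent of $W$, such that for $|A|=1$:

- the words $U_i$ have length in $[l+1,l+D]$, and $\sum|\alpha_i|\le C_0$;
- the words $U'_i$ have length in $[l-D,l+D]$, and $\sum|\beta_i|\le C_0l$.

For the unknot the first sum is absent. Induction then shows that a word of weight at least $2t$ is divisible by $\hbar^t$ in $\mathcal S(X)$. This proves the last assertion.

*Estimate.* Fix $\delta<1$ with $eC_0\delta\le1/2$. Take $V,\epsilon,N$ from Proposition 4, and put $\Lambda=\max(2,1/\epsilon,4C_0\delta^{-D})$. We claim that, for every integer $t\geq0$, each word of length $l\le\epsilon k$ and weight at least $2t$ satisfies
$$|\phi_x(W)|\le \mathsf B_t(l):=k^N\delta^l\big(\Lambda(l+Dt)/k\big)^t\qquad(x\in V).$$

Use induction on $t$ and, for fixed $t$, downward induction on $l$. If $t=0$ or $l+D>\epsilon k$, the last factor is at least 1 and Proposition 4 gives the claim. Otherwise apply (4.2). The first sum contributes at most
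$$C_0\delta\Big(1+\frac D{l+Dt}\Big)^t\mathsf B_t(l)\le eC_0\delta\,\mathsf B_t(l)\le\tfrac12\mathsf B_t(l).$$
In the second sum put $e_i'=\min(e_i,t)$. Since $|\hbar|\le2/k$, the induction hypothesis for $t-e'_i$ gives
$$|\hbar^{e_i}\phi_x(U'_i)|\le\delta^{-D}\Big(\frac2{\Lambda(l+Dt)}\Big)^{e'_i}\mathsf B_t(l)\le\frac{2\delta^{-D}}{\Lambda l}\mathsf B_t(l).$$
So this sum also contributes at most $\frac12\mathsf B_t(l)$, and the claim follows.

Taking $l=t=|m|$ proves (4.1) for $|m|\le\epsilon k$. For larger $|m|$, (2.5) gives $|\phi_x(z^m)|\le k^N4^{|m|}$, which suffices once $C\ge4/\epsilon$. ∎

## 5. Complex numbers of twists

The knot $K$ is obtained from an unknot $U$ by crossing changes. Let $\gamma_1,\dots,\gamma_n$ be the zero-framed crossing circles. They bound disjoint discs, each meeting $U$ in two points of opposite sign. For $s\in\mathbb Z^n$, let $K_s$ be obtained by $s_j$ full twists along the $j$-th disc. Then $K_0=U$, and $K=K_{s^*}$ for some $s^*\in\{\pm1\}^n$. The twists preserve the zero framing, and each $\gamma_j$ is null-homologous in $E_{K_s}$.

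Write $A=-e^{i\pi h/2}$. Color $K_s$ by $\ell$, and apply the fusion rule [KL] to the two strands through each disc. On the channel of dimension $b_j$, which is odd, $z_j$ acts by
$$z_j(b)=2\cos\pi h-2\cos\pi b_jh.$$
A full twist acts by $e^{i\pi h(b_j^2-1)/2}$; this fixes our positive direction of twisting. Hence, for every polynomial $P$, the Kauffman bracket is
$$\langle K_s(\ell),P(z)\rangle=\sum_bP(z(b))\,\theta_b^s\,\beta_{\ell,b},\qquad\theta_b^s=e^{i\pi h\sum_j s_j(b_j^2-1)/2},\tag{5.1}$$
with $\beta_{\ell,b}$ independent of $s$ and $P$. This holds over $\mathbb C(A)$, with $1\le b_j<2\ell$. It also holds at $h=1/k$ for $\ell<k$, with $1\le b_j<k$.

These brackets are, up to a fixed factor, the coefficients of the states. So at $h=1/k$ there are vectors $v_b\in\mathcal H_k$ with
$$Z_k(E_{K_s},P(z))=\sum_bP(z(b))\,\theta^s_b\,v_b,\qquad\sum_b|v_b(x)|\le k^N.\tag{5.2}$$
For the bound, take $s=0$ and choose $P$ so that $T_k(P(z))$ is a joint spectral projection of the $\gamma_j$. Then (2.5) bounds $\|v_b\|$, and there are at most $k^n$ indices $b$.

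The function $\psi(y)=\arccos^2(1-y/2)$ is holomorphic for $|y|<4$. Define
$$g_h(z)=\frac{\psi(z+2-2\cos\pi h)-\pi^2h^2}{2\pi}.$$
For $|z|\le3$ and $|h|\le1/10$, this is holomorphic, with $g_h(0)=0$ and $|g_h'|\le C_1$. It is real for real arguments. Expand
$$\exp\Big(\frac ih\sum_js_jg_h(z_j)\Big)=\sum_mc_m(s,h)z^m.\tag{5.3}$$
The left side equals $\theta_b^s$ at $z=z(b)$ in two situations that we will use: when $h=1/k$, $b_j<k$ and $z_j(b)\le3$; and when $b$ is fixed and $h$ is small.

Each $c_m$ is a polynomial in $s$ with a pole of order at most $|m|$ at $h=0$. Let $|s|$ be the sup norm. Cauchy's estimate on the polydisc of radius $R|m||h|$ gives
$$|c_m(s,h)|\le\Big(\frac e{R|m||h|}\Big)^{|m|}\qquad\text{if }0<R|m||h|\le1,\quad |s|\le\frac1{nC_1R}.\tag{5.4}$$

We use the Ehrenpreis cutoffs familiar from analytic microlocal analysis. Let $\chi_L$ be the convolution of the indicator of $[-\frac32,\frac32]$ with $L$ copies of a fixed smooth probability density, rescaled to $[-\frac1{2L},\frac1{2L}]$. Then $\chi_L=1$ on $[-1,1]$, it is supported in $[-2,2]$, and $|\chi_L^{(j)}|\le(CL)^j$ for $j\le L$. For $z\in\mathbb R^n$ put
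$$f_s(z)=\prod_j\chi_L(z_j)\,e^{iks_jg_{1/k}(z_j)}.$$

**Lemma 7.** *Let $\nu$ be a complex measure on $[0,4]^n$ of total variation at most $k^N$, with $|\int z^md\nu|\le k^N(C_2|m|/k)^{|m|}$ for all $m$. There is $\epsilon>0$, depending only on $C_2$ and $n$, with the following property. Put $L=\lceil\epsilon k\rceil$, $L'=L-n-1$ and*
$$P_\nu(s)=\sum_{|m|\le L'}c_m(s,1/k)\int z^md\nu .$$

1. *For complex $|s|\le\epsilon$, the $m$-th term has modulus at most $k^N2^{-|m|}$.*
2. *For real $|s|\le\epsilon$, we have $\int f_s\,d\nu=P_\nu(s)+O(e^{-ck})$, uniformly in $s$ and $\nu$.*

*Proof.* Part (1) is (5.4) with $R=2eC_2$.

For (2), note that $k|s|\le L$. For $1\le j\le L$, Cauchy's estimate on discs of radius $j/L$ bounds the $j$-th derivative of $e^{iks_ig_{1/k}}$ on $[-2,2]$ by $(e^{C_1}L)^j$. Hence $|\partial_i^Lf_s|\le(C_3L)^L$, with $C_3$ independent of $\epsilon$.

Write $f_s(z)=\int\hat f(\xi)e^{i\xi\cdot z}d\xi$, and put $\varrho=eC_3L$. Integration by parts gives
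$$|\hat f(\xi)|\le C\min\big(1,\ e^{-L}(\varrho/|\xi|)^L\big).$$
Choose $\epsilon$ so small that $enC_2\varrho/k\le1/2$. Since $a^a\le e^aa!$, the moment bound gives
$$\sum_{|m|=a}\frac{|\xi^m|}{m!}\Big|\int z^md\nu\Big|\le k^N\Big(\frac{|\xi|}{2\varrho}\Big)^a .$$
Therefore the remainder
$$\mathcal R(\xi)=\int\Big(e^{i\xi\cdot z}-\sum_{|m|\le L'}\frac{(i\xi)^mz^m}{m!}\Big)d\nu$$
is at most $k^N2^{-L'}$ for $|\xi|\le\varrho$, and at most $3k^N(|\xi|/\varrho)^{L'}$ for $|\xi|\ge\varrho$.

The Taylor coefficients of $f_s$ at $0$ are the $c_m(s,1/k)$. So
$$\int f_s\,d\nu-P_\nu(s)=\int\hat f\,\mathcal R\,d\xi=O(k^{N+n}2^{-L}).\qquad∎$$

Let $x_0$ be regular for $K$. It is also regular for $U$. For $x$ near $x_0$, consider the measures
$$\nu_U=\sum_bv_b(x)\,\delta_{z(b)},\qquad\nu_K=\sum_b\theta_b^{s^*}v_b(x)\,\delta_{z(b)}.$$
By (5.2) and Proposition 6, both satisfy the hypotheses of Lemma 7, with a common $C_2$ and hence a common $L$. Define
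$$F_k(s)=\sum_b\Big(\prod_j\chi_L(z_j(b))\Big)\theta_b^s\,v_b(x).$$
This is entire in $s$, and uniformly for $x$ near $x_0$,
$$\begin{aligned}
|F_k(s)|&\le k^N&&\text{if all }\operatorname{Im}s_j\ge0,\\
F_k(s)&=P_{\nu_U}(s)+O(e^{-ck})&&\text{for real $s$ near }0,\\
F_k(s)&=P_{\nu_K}(s-s^*)+O(e^{-ck})&&\text{for real $s$ near }s^*.
\end{aligned}\tag{5.5}$$
Note also that $P_{\nu_K}(0)=Z_k(E_K)(x)$.

## 6. The expansion at the unknot

The exterior $E_U$ is a solid torus, so $\mathcal S(E_U)=\mathbb C[A^{\pm1}][\mu]$. Substitute $A=-e^{i\pi h/2}$ and $\mu=-(\sigma+\sigma^{-1})$. This turns $z^m$ into a symmetric Laurent polynomial $\Pi_m(h,\sigma)$ in $\sigma$.

**Lemma 8.** *The degree of $\Pi_m$ is at most $C|m|$, and $\|\Pi_m(h,\cdot)\|_1\le(C|m||h|)^{|m|}$ for $|m||h|\le1$.*

*Proof.* The element $z^m$ is a combination of cables of a fixed link, each with at most $|m|$ strands. The coefficients have total modulus at most $C^{|m|}$. Cut an annular diagram of such a cable along a radius. The resulting tangle has $O(|m|^2)$ crossings, and $O(|m|)$ cups, caps and endpoints. This gives the degree bound.

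Evaluate the tangle in Kauffman's two-state tensor model. Cups and caps have the matrix $\left(\begin{smallmatrix}0&iA\\-iA^{-1}&0\end{smallmatrix}\right)$. A crossing is $A^{\pm1}\mathrm{id}+A^{\mp1}\,\mathrm{cup}\circ\mathrm{cap}$. The annular closure is the trace against a tensor power of $\operatorname{diag}(-\sigma,-\sigma^{-1})$.

At $h=0$ a crossing is minus the flip, so in general its norm is at most $1+C|h|$. For $|\sigma|=1$ and $|m||h|\le1$, it follows that
$$|\Pi_m|\le C^{|m|}(1+C|h|)^{C|m|^2}\le C'^{\,|m|}.$$
The same bound holds for each coefficient. By Proposition 6, each coefficient vanishes to order $|m|$ at $h=0$. Schwarz's lemma finishes the proof. ∎

Put
$$G_m=c_m\Pi_m,\qquad G_m^\sharp=e^{h\mathcal D}\big[(\sigma-\sigma^{-1})G_m\big].$$
Both are holomorphic at $h=0$. Take $R$ large and consider the domain
$$|s|\le\frac1{nC_1R},\qquad|h|\le\frac1{R(1+|m|)},\qquad\tfrac12\le|\sigma|\le2 .$$
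By (5.4) and Lemma 8, $\|G_m\|_1\le(eC/R)^{|m|}$ there. Applying $e^{h\mathcal D}$ and evaluating at $\sigma$ cost a factor $C^{1+|m|}$, with $C$ independent of $R$. So for $R$ large, both $G_m$ and $G_m^\sharp$ are $O(2^{-|m|})$ on this domain.

By Cauchy's estimates, their $J$-th Taylor coefficients in $h$ are $O(2^{-|m|}(1+|m|)^J)$. Their Taylor remainders of order $J$ obey the same bound times $|h|^J$. These bounds are summable in $m$. In particular, summing Taylor coefficients defines a formal series
$$\sum_mG_m=\sum_jh^jQ_j(s,\sigma),$$
with each $Q_j$ holomorphic for small $s$ and $\frac12<|\sigma|<2$.

The moments of $\nu_U$ are the values at $x$ of $\Pi_m(1/k,M)(M-M^{-1})Z_k^0$. By Lemma 7(1), the terms of $P_{\nu_U}$ with $|m|>\sqrt k$ sum to $O(k^{-\infty})$. To the other terms apply (2.4) and the remainder bounds. For $x\in\mathbb R\lambda$ near $x_0$ and small complex $s$, we obtain the uniform asymptotic expansion
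$$\frac{P_{\nu_U}(s)}{\mathcal E_k}\sim e^{\mathcal D/k}\Big[(\sigma-\sigma^{-1})\sum_jk^{-j}Q_j(s,\sigma)\Big],\tag{6.1}$$
where the right side is expanded formally in $1/k$.

By the Conway skein relation, $\Delta_{K_s}$ is affine in each $s_j$, because the oriented smoothing in the $j$-th twist region does not depend on $s_j$. So $\Delta_{K_s}(t)=\Delta(s,t)$ for some $\Delta\in\mathbb Z[s,t^{\pm1}]$.

**Lemma 9.** $\Delta(s,\sigma^2)\,Q_0(s,\sigma)=1$.

*Proof.* We use the formal Melvin–Morton–Rozansky theorem [BG]. It states that for any knot $K'$ one has $J^{K'}_\ell(e^{-2\pi ih})=\sum_{j,a\ge0}b_{j,a}h^j(\ell h)^a$ in $\mathbb C[[h]]$, with $\sum_ab_{0,a}y^a=1/\Delta_{K'}(e^{2\pi iy})$.

Fix $\ell$, and put $\beta_b=\beta_{\ell,b}/\langle U(\ell)\rangle$, which is meromorphic near $h=0$. By (5.1),
$$\Pi_m(h,e^{i\pi\ell h})=\sum_bz(b)^m\beta_b .$$
Also by (5.1), the function $J_\ell(s,h):=\sum_b\theta_b^s\beta_b$ equals $J_\ell^{K_s}(e^{-2\pi ih})$ for integral $s$. Its Laurent coefficients in $h$ are polynomials in $s$.

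By (5.3), $J_\ell(s,h)=\sum_mG_m(s,h,e^{i\pi\ell h})$ uniformly on small circles about $h=0$. By the maximum principle, the sum also converges uniformly inside them. So the Taylor series of $J_\ell(s,h)$ is $\sum_jh^jQ_j(s,e^{i\pi\ell h})$.

Write $Q_j(s,e^{i\pi y})=\sum_aQ_{j,a}(s)y^a$. The coefficient of $h^t$ in $J_\ell$ is $\sum_{a\le t}Q_{t-a,a}(s)\ell^a$. This is polynomial in $s$ for every $\ell$, so each $Q_{j,a}$ is a polynomial. By the quoted theorem,
$$\Delta(s,e^{2\pi iy})\sum_aQ_{0,a}(s)y^a=1$$
for $s\in\mathbb Z^n$. Each coefficient of this identity is polynomial in $s$, so it holds for all $s$. ∎

## 7. Proof of Theorem B

### 7.1 Propagation of expansions

We use the classical **two-constants theorem**. Let $\Omega$ be a bounded plane domain and $S\subset\Omega$ a closed disc. Alternatively, let $\Omega$ be a half-disc and $S$ its diameter, with functions continuous up to $S$. For each compact subset of $\Omega$ there is $\vartheta\in(0,1)$ with the following property. If $f$ is holomorphic, $|f|\le B$ on $\Omega$, and $|f|\le b\le B$ on $S$, then $|f|\le b^\vartheta B^{1-\vartheta}$ on that subset.

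**Lemma 10.** *Let $I$ be a compact interval, $\Omega\subset\mathbb C$ a domain, and $S\subset\Omega$ a closed disc. Let $u_k:\Omega\to C(I)$ be holomorphic and $O(k^N)$ on compact sets. If $u_k\sim\sum k^{-j}a_j$ uniformly on $S$, then the $a_j$ extend holomorphically to $\Omega$, and the expansion holds uniformly on compact sets.*

*Proof.* We use Richardson extrapolation. Given $J$, choose $t_0,\dots,t_{J-1}$ with $\sum_it_i2^{-ij}=\delta_{j0}$ for $0\le j<J$. Then $\tilde u_k=\sum_it_iu_{2^ik}$ is $a_0+O(k^{-J})$ on $S$, and $O(k^N)$ on compact sets.

Let $\Omega'\Subset\Omega$ be a subdomain containing $S$. The two-constants theorem gives $\tilde u_{2k}-\tilde u_k=O(k^{N-\vartheta J})$ on $\Omega'$, with $\vartheta$ independent of $J$. For large $J$, the sequence $\tilde u_{2^i}$ therefore converges uniformly on $\Omega'$ to an extension of $a_0$. Exhausting $\Omega$ extends $a_0$ to $\Omega$. Repeating the argument with $k(u_k-a_0)$, and so on, extends every $a_j$.

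Finally, the two-constants theorem gives $u_k-\sum_{j<J}k^{-j}a_j=O(k^{N-\vartheta J})$ on $\Omega'$. As $J$ is arbitrary, this is the full expansion. ∎

### 7.2 The expansion on the abelian line

Let $I\subset\mathbb R\lambda$ be a small compact interval centered at $x_0$. Define $s(\zeta)$ by
$$s_j(\zeta)=\zeta\ \text{ if }s_j^*=1,\qquad s_j(\zeta)=\frac\zeta{1-2\zeta}\ \text{ if }s_j^*=-1 .$$
These Möbius maps preserve the upper half-plane $\mathbb H$, and $s(0)=0$, $s(1)=s^*$.

Let $\mathbb D_0$ and $\mathbb D_1$ be small discs about $0$ and $1$. As functions of $x\in I$, the quotients
$$\frac{P_{\nu_U}(s(\zeta))}{\mathcal E_k}\ \text{ on }\mathbb D_0,\qquad\frac{F_k(s(\zeta))}{\mathcal E_k}\ \text{ on }\mathbb H,\qquad\frac{P_{\nu_K}(s(\zeta)-s^*)}{\mathcal E_k}\ \text{ on }\mathbb D_1$$
are holomorphic maps into $C(I)$. By Lemma 7(1) and (5.5), all three are $O(k^N)$.

Choose closed discs $S_i\subset\mathbb D_i\cap\mathbb H$. Apply the two-constants theorem on half-discs to (5.5). It shows that the first two maps differ by $O(e^{-ck})$ on $S_0$, and the last two differ by $O(e^{-ck})$ on $S_1$.

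The first map has the expansion (6.1). Lemma 10 carries it to $\mathbb H$, and then to $\mathbb D_1$. The coefficients $a_j(\zeta)\in C(I)$ are continued analytically along the way. At $\zeta=1$ we obtain
$$Z_k(E_K)/\mathcal E_k\sim\sum_jk^{-j}f_j\quad\text{uniformly on }I,\qquad f_j=a_j(1).\tag{7.1}$$
By Lemma 9, the identity $\Delta(s(\zeta),\sigma^2)\,a_0(\zeta)=\sigma-\sigma^{-1}$ holds on $\mathbb D_0$. It persists under continuation, which gives the stated formula for $f_0$.

Next we extend the $f_j$ holomorphically in $x$. Let $a_{j,l}(\zeta)$ be the $l$-th Chebyshev coefficient of $a_j(\zeta)$ on $I$. For fixed $j$, these are holomorphic in $\zeta$ and locally bounded, uniformly in $l$.

For $\zeta\in S_0$, (6.1) shows that $a_j(\zeta)$ is holomorphic for $\frac12<|\sigma|<2$. So $a_{j,l}=O(e^{-cl})$ on $S_0$, with $c$ independent of $j$. Two applications of the two-constants theorem give $a_{j,l}(1)=O(e^{-c'l})$, with $c'$ independent of $j$. The Chebyshev series thus extend all the $f_j$ to one complex neighborhood of $I$.

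### 7.3 Away from the line

We first prove Gaussian decay near $x_0$:
$$|Z_k(E_K)(x)|\le k^Ne^{-ckp^2}.\tag{7.2}$$
Apply Proposition 6 to the longitude, so that $z=\lambda-d$. Put
$$\Phi(t)=\big(e^{tkT_k(z)}Z_k(E_K)\big)(x).$$
Summing the exponential series with (4.1) gives $|\Phi(t)|\le k^N$ on a fixed disc $|t|\le t_0$.

The eigenvalue of $T_k(z)$ on $\Psi'_a$ is $4\sin^2(\pi a/2k)+O(k^{-2})$. Hence, on the part of the disc where $\operatorname{Re}t\le-t_0/4$, (2.2) gives
$$|\Phi(t)|\le k^N\sum_{a\in\mathbb Z}e^{-ck[\sin^2(\pi a/2k)+(p-a/2k)^2]}\le k^{N'}e^{-c'kp^2}.$$
Here we used $\sin^2\pi y+(p-y)^2\ge cp^2$ for $|p|\le\frac12$ and all real $y$. The two-constants theorem, evaluated at $t=0$, proves (7.2).

Now put $\Xi_J=Z_k(E_K)-\mathcal E_k\sum_{j<J}k^{-j}f_j$. The coordinate $\operatorname{Im}w$ is a nonzero multiple of $p$, and $|\mathcal E_k|$ is a constant times $k^{1/4}e^{-c_0k(\operatorname{Im}w)^2}$ for some $c_0>0$. So $\Xi_J=O(k^Ne^{-ck(\operatorname{Im}w)^2})$ on a fixed neighborhood of $x_0$, with $N$ and $c$ independent of $J$.

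Let $\varrho=R\sqrt{(\log k)/k}$, and let $w$ lie in a slightly smaller neighborhood.

- If $|\operatorname{Im}w|\ge\varrho$, then $\Xi_J=O(k^{N-cR^2})$.
- If $0<|\operatorname{Im}w|\le\varrho$, consider the half-disc containing $w$, with center $\operatorname{Re}w$ and radius $2|\operatorname{Im}w|$. The holomorphic function $\Xi_J/\mathcal E_k$ is $O(k^{N+4c_0R^2})$ on it. By (7.1), it is $O(k^{-J})$ on the diameter. So $\Xi_J=O(k^{1/4+N+4c_0R^2-\vartheta J})$ at $w$, where $\vartheta$ is an absolute constant by scale invariance.

On the line itself (7.1) applies. Taking first $R$ and then $J$ large makes $\Xi_J$ smaller than any prescribed power of $k$. Since $\mathcal E_kk^{-j}f_j=O(k^{1/4-j})$, the estimate of Theorem B follows for every $J$. ∎

## 8. Proof of Corollary C

The proof of Lemma 5 shows that an abelian representation with $\Delta_K(\sigma^2)\ne0$ is not a limit of irreducible ones. Since $\mathcal M(E_K)$ is compact, $\mathcal G_K$ is open.

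By (2.1), the $\Psi_\ell$-coefficient of $\xi\in\mathcal H_k$ is a constant, depending only on $k$, times
$$\int_{-1/2}^{1/2}\xi\Big(p\mu-\frac\ell{2k}\lambda\Big)e^{-i\pi\ell p}\,dp .$$
Let $y=\ell/k$ range over a compact subset of $\mathcal G_K$. The segment of integration meets $\varpi^{-1}(r(\mathcal M(E_K)))$ only at $p=0$, and that point is regular.

Apply the formula to $Z_k(E_K)$, using Theorems A and B, and to $Z_k^0$, using (2.3). Divide the two results. With $f=\sum k^{-j}f_j$ and a small fixed $\eta>0$, Laplace's method gives, uniformly,
$$2i\sin(\pi y)\,J_\ell^K(e^{-2\pi i/k})\sim-\frac{\int_{-\eta}^\eta e^{-2\pi ikp^2/\tau}f(-\frac y2+\frac p\tau)\,dp}{\int_{-\eta}^\eta e^{-2\pi ikp^2/\tau}\,dp}\sim-\big(e^{-\mathcal D/k}f\big)\big|_{w=-y/2}.$$

The knot state is odd, and it is periodic along $\mathbb R\lambda$. So the $f_j$ are odd about $w=0$ and $w=-\frac12$, and $\mathcal D$ preserves this property. Dividing the coefficients by $2i\sin\pi y$ therefore gives analytic functions $B_j$ on all of $\mathcal G_K$, with $B_0=1/\Delta_K(e^{2\pi iy})$. The division costs at most one power of $k$ in the remainder, which is recovered by taking one more term.

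Finally, [GL] proves that for small complex $z$,
$$J^K_\ell(e^{z/\ell})\sim\sum_j\frac{P_j(e^z)}{\Delta_K(e^z)^{2j+1}}\Big(\frac z\ell\Big)^j\qquad(\ell\to\infty),$$
where the $P_j$ are Rozansky's Laurent polynomials. Comparing the two expansions at small rational $y$ gives
$$B_j(y)=(-2\pi i)^j\,\frac{P_j(e^{-2\pi iy})}{\Delta_K(e^{2\pi iy})^{2j+1}}.$$
By analyticity this holds on the whole component of $0$ in $\mathcal G_K$. ∎

## References

- [BG] D. Bar-Natan, S. Garoufalidis, *On the Melvin–Morton–Rozansky conjecture*, Invent. Math. 125 (1996).
- [BGMW] I. Biswas, S. Gupta, M. Mj, J. P. Whang, *Surface group representations in SL₂(ℂ) with finite mapping class orbits*, arXiv:1707.00071.
- [BHMV] C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995).
- [Bu1] D. Bullock, *Rings of SL₂(ℂ)-characters and the Kauffman bracket skein module*, Comment. Math. Helv. 72 (1997).
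- [Bu2] D. Bullock, *A finite set of generators for the Kauffman bracket skein algebra*, Math. Z. 231 (1999).
- [BFK] D. Bullock, C. Frohman, J. Kania-Bartoszyńska, *Understanding the Kauffman bracket skein module*, J. Knot Theory Ramifications 8 (1999).
- [Ch] L. Charles, *Torus knot state asymptotics*, arXiv:1107.4692.
- [CM] L. Charles, J. Marché, *Knot state asymptotics I: AJ conjecture and abelian representations*, Publ. Math. IHÉS 121 (2015), 279–322; arXiv:1107.1645.
- [CM2] L. Charles, J. Marché, *Knot state asymptotics II: Witten conjecture and irreducible representations*, Publ. Math. IHÉS 121 (2015), 323–361.
- [De] R. Detcherry, *Asymptotic formulas for curve operators in TQFT*, arXiv:1206.0887.
- [GL] S. Garoufalidis, T. T. Q. Lê, *Asymptotics of the colored Jones function of a knot*, Geom. Topol. 15 (2011); arXiv:math/0508100.
- [Ha] K. Habiro, *On the quantum sl₂ invariants of knots and integral homology spheres*, Geom. Topol. Monogr. 4 (2002).
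- [KL] L. Kauffman, S. Lins, *Temperley–Lieb Recoupling Theory and Invariants of 3-Manifolds*, Princeton University Press, 1994.
- [MP] J. Marché, T. Paul, *Toeplitz operators in TQFT via skein theory*, arXiv:1108.0629.
- [MS] J. Morgan, P. Shalen, *Valuations, trees, and degenerations of hyperbolic structures I*, Ann. of Math. 120 (1984).
- [Pr] J. Przytycki, *Fundamentals of Kauffman bracket skein modules*, Kobe J. Math. 16 (1999).
- [PS] J. Przytycki, A. Sikora, *On skein algebras and SL₂(ℂ)-character varieties*, Topology 39 (2000).
- [Ro] L. Rozansky, *The universal R-matrix, Burau representation and the Melvin–Morton expansion of the colored Jones polynomial*, Adv. Math. 134 (1998).
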